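# Finite-dimensional Nichols algebras over finite groups in characteristic zero

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a conjugacy class generating a finite non-solvable group supports a finite-dimensional Nichols algebra in characteristic zero only if it is isomorphic, as a rack, to the transpositions of $S_5$. This completes the classification of finite-dimensional Nichols algebras over finite groups. It also proves the conjecture that every finite-dimensional pointed Hopf algebra over a non-abelian finite simple group is a group algebra.

## 1. Introduction

Minets [Mi] showed that PBW bases of quantum wreath products are governed by the associative Yang–Baxter equation. The universal algebra generated by the components $r_{ij}$ of a skew-symmetric square-zero solution is the Fomin–Kirillov algebra $FK_n$, which maps onto the Nichols algebra of the transpositions of $S_n$.

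Every Yetter–Drinfeld module $V$ over a finite group has a Nichols algebra $\mathcal B(V)$. Deciding when it is finite-dimensional is the basic problem in the classification of pointed Hopf algebras. Over an algebraically closed field of characteristic zero, the following was known.

- Braidings of diagonal type were classified in [H], and non-simple modules over non-abelian groups in [HV1, HV2].
- Simple modules over solvable groups were classified in [AHV], building on [HMV].
- For non-solvable groups the problem was open. The only known examples were $FK_5$ and its twist. The transpositions of $S_n$, $n\ge6$, were excluded in October 2026 [AAHLRV]; see also [Z].
- Non-abelian simple groups were conjectured to have no examples. This was known for the alternating groups [AFGV1], most sporadic groups [AFGV2], and many groups of Lie type, including the Chevalley groups other than $PSL_2(Q)$ with $Q\equiv3\pmod 4$ [AC].

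**Theorem A.** *Let $G$ be a finite non-solvable group, and let $V$ be a Yetter–Drinfeld module whose support $X$ is a conjugacy class generating $G$. Then $\mathcal B(V)$ is finite-dimensional if and only if $X$ is isomorphic as a rack to the transpositions of $S_5$, $\dim V_x=1$, and $x$ acts on $V_x$ by $-1$.*

These conditions describe the two known algebras of dimension $8294400$, so we need only prove necessity.

**Corollary B.** *Every finite-dimensional Nichols algebra over a finite group is a braided tensor product of algebras listed in [H], [HV1], [HV2], and of known algebras of simple modules, of dimensions $12$, $72$, $576$, $1280$, $5184$, $326592$ and $8294400$.*

Indeed, restrict to the group generated by the support, and join two simple summands when $c^2\neq\mathrm{id}$ on their tensor product. Each connected component is covered by [H], [HV1], [HV2], [AHV] or Theorem A.

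**Corollary C.** *A finite-dimensional pointed Hopf algebra whose group of group-likes is non-abelian simple is a group algebra.*

Indeed, a simple summand of its infinitesimal braiding either has trivial support, and so generates a polynomial ring, or is excluded by Theorem A.

**Method.** We use reduction modulo $p$, introduced in [HMV, AHV], and the semisimplification functor of [AAHLRV]. There are three new ingredients:

1. A rigidity statement: in a counterexample, reduction modulo $p$ creates almost no new relations (§3).
2. Families of primitive elements in the semisimplification that need no small subracks (§4).
3. An obstruction in degree three, given by the Euler number of a Seifert fibration over a modular curve (§5).

The third was suggested by the link with Hurwitz spaces [ETW, KS], by [HLV], and by the degree argument of [Ch]. The proof uses the classification of finite simple groups, standard facts from [GLS] and [Atlas], and the results quoted in §2, some of which were obtained by computer.

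## 2. Quoted results and a minimal counterexample

Fields are algebraically closed. Two modules are *linked* if $c^2\ne\mathrm{id}$ on their tensor product. The *twist* of a simple module $M$ is the scalar by which $x$ acts on $M_x$. A subrack $Y$ is *indecomposable* if it is one class of $\langle Y\rangle$. If also $|Y|>1$, its *type* is $\langle Y\rangle/Z(\langle Y\rangle)$.

We use constantly the following fact, obtained by passing to associated graded objects. If a module $U$ consists of primitive elements of a finite-dimensional braided Hopf algebra, then the sum of its composition factors has a finite-dimensional Nichols algebra.

In (F1)–(F4) the Nichols algebra is assumed finite-dimensional.

**(F1)** [AHV, Theorem 1.2] In characteristic zero, suppose that the support is a class generating a group whose solvable radical is larger than its hypercentre. Then the homogeneous components are lines, and the support has one of these types:

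| type | $S_3$ | $A_4$ | $F_{20}=5{:}4$ | $F_{42}=7{:}6$ | $S_4$ |
|---|---|---|---|---|---|
| elements | transpositions | order 3 | order 4 | order 6 | transpositions or 4-cycles |
| derived group | $C_3$ | $C_2^2$ or $Q_8$ | $C_5$ | $C_7$ | $A_4$ or $SL_2(3)$ |

The twist is $-1$, except for one module of type $A_4$ whose twist has order 3. The module of type $A_4$ with twist $-1$ gives dimension 72, but its reduction modulo 2 gives dimension 36.

**(F2)** [HV1] Over any field, suppose two simple modules are linked and their supports generate a non-abelian group. Then that group is solvable and both supports have at most 4 elements. If the supports do not commute, the group is a quotient of $\Gamma_2$, $\Gamma_3$ or $\Gamma_4$, with supports of sizes $(2,2)$, $(3,2)$ or $(4,2)$. Here $\Gamma_n$ is a central extension of the dihedral group of order $2n$, and $|\Gamma_n'|=n$. In characteristic zero, one of the twists is $-1$. In the case $(3,2)$ the dimension is then 2304 or 10368, and it drops to 1152 modulo 3.

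**(F3)** [HV2] Over any field, consider at least four simple modules with connected linking graph, whose supports generate the group. Then every support has at most 2 elements.

**(F4)** [H] In characteristic zero, consider a connected diagonal diagram of rank two with edge label $\lambda$ and both vertex labels $q\ne\pm1$. Then $\lambda=q^{-1}$, or $q$ has order 3 and $q\lambda$ has order 4.

**(G1)** [GT] Suppose the conjugates of $x$ generate a finite group. If the proper subgroups $H\ni x$ with $H=\langle x^H\rangle$ all lie in one proper subgroup, then $x$ lies in a unique maximal subgroup.

**(G2)** [GTT, Theorem 3] Let $x$ be a 2-element of order at least 8 in a group with trivial solvable radical. Suppose $\langle x\rangle$ is subnormal in every proper overgroup. Then one of the following holds:

- the group is $M_{10}$ and $x$ has order 8;
- it is $L_2(Q)$ or $PGL_2(Q)$, and $x$ lies in a non-split torus;
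- its socle is $S^n$ with $n>1$, and the group induced on $S$ is $M_{10}$, or is $L_2(Q)$ or $PGL_2(Q)$ with $Q\geq7$ a Mersenne prime.

**(G3)** [AFGV1, AFGV2, FV] Let $S$ be $A_n$ with $n\ge7$, a sporadic group, or the Tits group. Suppose a class of elements of order $>2$ in $\operatorname{Aut}S$ is a quotient of the support of a finite-dimensional Nichols algebra in characteristic zero. For $A_n$, the class consists of 3-cycles, of elements of type $(2,2,3)$ with $n=7$, or of $p$-cycles with $p$ prime and $n\in\{p,p+1\}$. Otherwise only the following element orders occur:

- $M_{11}$: 8, 11. $M_{12},M_{22},HS,McL$: 11. $M_{23},M_{24},Co_2,Co_3$: 23.
- $Suz,Co_1,J_2$: the class 3A. $J_1$: 15, 19. $J_3$: 5, 19. $J_4$: 29, 43.
- $Ru,Fi_{24}'$: 29. $O'N$: 31. $Ly$: 37, 67. $Fi_{22}$: 22. $B$: 46, 47.
- $M$: 32, 41, 46, 47, 59, 69, 71, 87, 92, 94.
- Outer classes of $McL$, $J_3$, $O'N$: 22, 34, 38 respectively.

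### The counterexample

From now on, $V$ is a counterexample to Theorem A of least dimension. Replacing $G$ by its image in $GL(V)$, we assume that $G$ acts faithfully. Every proper indecomposable subrack with more than one element has a type from (F1), or has type $S_5$. If there is such a subrack, then $\dim V_x=1$.

For a prime $p$, let $\mathcal O$ be a valuation ring of $\overline{\mathbb Q}$ above $p$, with residue field $\mathbb F$. Choose a graded $G$-stable $\mathcal O$-lattice in $V$, and let $\bar V$ be its reduction.

Put $Z=Z(G)$ and $\bar G=G/Z$. We use the same letters for elements of $G$ and their images in $\bar G$.

**Lemma 2.1.** *The modules $V$ and $\bar V$ are simple. For $x\in X$ we have $\bar G=S^n\langle x\rangle$, where $S$ is non-abelian simple and $S^n$ is the unique minimal normal subgroup. Moreover $G'$ is perfect and $G=G'\langle x\rangle$.*

*Proof.* Two composition factors would contradict (F2). So $Z$ acts by a faithful character $\omega$.

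By (F1), the solvable radical of $G$ is its hypercentre. Suppose this is larger than $Z$. Then some $g$ in the second centre has $[g,x]=\epsilon\in Z$ of prime order $p$. Modulo $p$, the module $\bar V$ is defined over $G/\langle\epsilon\rangle$, and it is simple by (F2). The central element $g$ of that group moves $\bar V_x$, so it does not act by a scalar. This is a contradiction.

So $\bar G$ has trivial solvable radical. Let $N$ be the product of the simple factors of its socle that are not centralized by $x$. If $N\langle x\rangle$ were proper, it would have type $S_5$. Then $X$ would centralize all the other factors, forcing $\bar G=S_5=N\langle x\rangle$. Thus $\bar G=N\langle x\rangle$.

If $x$ had several orbits on the factors, each would give type $S_5$. Then $x$ would invert a subgroup $C_3^2$, contrary to (F1). The last assertion follows. ∎

Let $q$ be the twist of $V$, and let $o$ be the order of $x$ in $\bar G$. For $x\in H\le\bar G$, let $D(H,x)$ be the smallest subnormal subgroup of $H$ containing $x$. It is generated by its own class of $x$. So if $H$ is proper, $D(H,x)$ is either $\langle x\rangle$ or generated by a subrack of known type.

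## 3. Rigidity under reduction

The braid group acts on $X^n$ by Hurwitz moves, and Nichols algebras are graded by the orbits $O$. Let $A$ be the reduction of the $\mathcal O$-subalgebra of $\mathcal B(V)$ generated by the lattice. It is a pre-Nichols algebra of $\bar V$ with the same graded dimension as $\mathcal B(V)$.

For $f\in V^*$, the left derivation $\partial_f$ is given on products of vectors $v_i$ of degrees $x_i$ by
$$\partial_f(v_1\cdots v_n)=\sum_i f(x_1\cdots x_{i-1}v_i)\,v_1\cdots\widehat{v_i}\cdots v_n .$$

**Proposition 3.1.**

(a) *The group $G'$ acts trivially on the common kernel $K(A)$ of the left derivations of $A$.*

(b) *Suppose no tuple in $O$ has a run of consecutive entries that generates $G$ and has central product. Then $\dim\mathcal B(V)[O]=\dim\mathcal B(\bar V)[O]$.*

*Proof.* Let $R$ be an orbit-graded pre-Nichols quotient of $A$, and let $P$ be its space of primitives of length at least 2. By (F2), no composition factor of $P$ is linked to $\bar V$. Hence every factor has central degree and is one-dimensional. The perfect group $G'$ therefore acts trivially on $P$.

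If $P[O]\ne0$, then $O$ is $G'$-stable, so its entries generate $G$. Its product is central, so $O$ is stable under conjugation by its entries, hence under $G$. Choose a $G$-eigenvector $e\in P[O]$.

For homogeneous $v\in\bar V$, the braided commutator $[v,e]$ is primitive and has non-central degree, so it vanishes. Thus $\mathbb F[e]$ is a normal Hopf subalgebra, $R$ is free over it, and $R/eR$ is again such a quotient.

Iterating from $R=A$ we reach $\mathcal B(\bar V)$, which proves (b). For (a), filter $K(R)$ by the powers of $e$. The quotients embed in $e^i\otimes K(R/eR)$. By induction, all composition factors of $K(A)$ are one-dimensional. ∎

Part (b) applies to all orbits in proper subracks, to all pairs, and to all triples with non-central product.

**Lemma 3.2.**

(a) *Suppose $x,y\in X$ neither commute nor generate $G$. Then they generate an indecomposable subrack, or $q=-1$ and $\langle x,y\rangle$ is a quotient of $\Gamma_2$ or $\Gamma_4$.*

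(b) *Let $Y\ne X$ be indecomposable with $|Y|>1$. If $y\in X$ does not centralize $Y$ and $\langle Y,y\rangle\ne G$, then $Y\cup\{y\}$ lies in a proper indecomposable subrack. Consequently $X\to\bar G$ is injective, and if $Y$ has type $A_4$, $F_{20}$ or $F_{42}$, then $x$ is not real in $\bar G$.*

(c) *Type $A_4$ occurs only if $q$ has order 3.*

(d) *If $q\ne-1$, then $q$ has odd prime order $\ell$, $\dim V_x=1$, and $c^2=\mathrm{id}$ on $V_x\otimes V_y$ for distinct commuting $x,y$.*

*Proof.* Parts (a) and (b) follow from (F2), since Proposition 3.1(b) excludes the case $(3,2)$. For the consequences in (b), consider a central translate of $Y$, or the elements of $X$ lying over $Y^{-1}$. Part (c) follows from (F1) and Proposition 3.1(b).

For (d), note that $q\neq1$. If $\dim V_x>1$, then $q$ has order 3 by (F4). Then $1+c$ is invertible on $V_x\otimes V_x$ but singular modulo 3, which is impossible.

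Let $N$ be the order of $q$, and let $p\mid N$. A non-zero vector of $V_x$ has nilpotency order $N$. Modulo $p$ this order becomes the $p'$-part of $N$, or $p$ if that part is 1. Hence $N=p$.

Finally, suppose commuting vectors $a,b$ have edge label $\lambda\ne1$. By (F4), either $\lambda\equiv1$ modulo $\ell$, or $q\lambda\equiv1$ modulo 2. So $(\operatorname{ad}a)b$ or $(\operatorname{ad}a)^2b$ gives a new relation, contrary to Proposition 3.1(b). ∎

### Pairs

Let $q=-1$ and $x\ne y$. Assume that $\dim V_x=1$ or $\langle x,y\rangle=G$. Let $m=m(x,y)$ be the length of the Hurwitz orbit of $(x,y)$, and put $\delta=xyx\cdots=yxy\cdots$, with $m$ factors.

Choose lattice vectors $a\in V_x$ and $b\in V_y$, and homogeneous integral functionals $a^*,b^*$ with $a^*(a)=b^*(b)=1$.

- If $m$ is even, $\delta$ acts on $V_x$ and $V_y$ by scalars $\eta$ and $\xi$.
- If $m$ is odd, $\delta^2$ acts on them by a scalar. We arrange that $\delta a=\xi b$, $\delta b=\eta a$, $\xi=\eta$ and $b^*\delta=\xi a^*$.

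In both cases $(-c)^m(a\otimes b)=\lambda\,a\otimes b$, where $\lambda=\xi\eta$.

**Proposition 3.3.** $\lambda=1$.

*Proof.* Let $A_n=aba\cdots$ and $B_n=bab\cdots$ have $n$ letters. Since $a^2=b^2=0$, for $n\geq2$ we have
$$\partial_fA_n=f(a)B_{n-1}+f(gv)A_{n-1},$$
where $v$ is the last letter and $g$ is the degree of $A_{n-1}$. The degree of $gv$ lies in $\{x,y\}$ in only two cases: $gv=-\xi^ib$ if $n=im$, and $gv=\eta^ia$ if $n=im+1$. Symmetric formulas hold for $B_n$.

Let $\varphi_n$ and $\psi_n$ be the functionals obtained by applying $\partial_{a^*}$ and $\partial_{b^*}$ alternately $n$ times, starting with $\partial_{a^*}$ and $\partial_{b^*}$ respectively. By induction, for $m\nmid n$,
$$\varphi_n(A_n)=\psi_n(B_n)=\prod_{0<im<n}(1-\lambda^i),\qquad \varphi_n(B_n)=\psi_n(A_n)=0. \tag{1}$$
By looking at the last letter removed, we also see that:

$(*)$ $\varphi_n$ and $\psi_n$ vanish on products of vectors whose degrees lie outside $\{x,y\}$.

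Now let $n=jm$ and $\varrho=A_n+\xi^jB_n$. Then
$$\partial_f\varrho=(1-\lambda^j)f(a)B_{n-1}. \tag{2}$$
The dual computation uses $\partial_{a^*}^2=\partial_{b^*}^2=0$. For $v\in V$ and $w$ of length $n-1$, it gives
$$(\varphi_n+\eta^j\psi_n)(wv)=(1-\lambda^j)\,f_n(v)\,\varphi_{n-1}(w), \tag{3}$$
where $f_n\in\{a^*,b^*\}$ is the last functional used in $\varphi_n$.

Fix $p$, let $j$ be the order of $\lambda$ modulo $p$, and suppose $\lambda^j\ne1$. By (2), $\varrho$ reduces to an element of $K(A)$. By (3), the functional
$$\Theta=(\varphi_n+\eta^j\psi_n)/(1-\lambda^j)$$
is integral. By (1), $\Theta(\varrho)$ is a unit.

Since $G'$ is transitive on $X$ and $|X|>4$, some $g\in G'$ moves $\{x,y\}$ to a disjoint pair. Then $\Theta(g\varrho)=0$ by $(*)$, contradicting Proposition 3.1(a). So the order of $\lambda$ is prime to every $p$. ∎

## 4. Semisimplification

Let $\sigma\in\bar G$ have prime order $p$, and lift it to a $p$-element of $G$. It acts with order $p$ on $\mathcal B(\bar V)$.

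Semisimplification with respect to $\sigma$ is a braided monoidal functor $\Phi$ to Yetter–Drinfeld modules over $C_G(\sigma)$ with values in the Verlinde category [AAHLRV, §2]. It kills free $\langle\sigma\rangle$-modules and sends the trivial module to an even line. It sends the Jordan block of size $p-1$ to a line, which is odd if $p>2$.

So $\Phi\mathcal B(\bar V)$ is a finite-dimensional braided Hopf algebra on which $\sigma$ acts trivially. We use only primitives lying in super vector spaces, and regard them as Yetter–Drinfeld modules over $C_G(\sigma)\times C_2$.

For $q=-1$ we have three kinds of primitives, each with self-braiding $-1$.

**Fixed points.** If $\sigma$ fixes $x$, and either $\sigma\in\langle x\rangle$ or $\dim V_x=1$, then $\bar V_x$ survives under $\Phi$.

**The elements $u_Y$.** Let $p=2$, and let $Y=\{x,y\}$ be a $\sigma$-orbit to which Proposition 3.3 applies. Take $b=\sigma a$, so that $\xi=\eta=1$ in $\mathbb F$. By (1)–(3),
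$$A_m=B_m,\qquad \varphi_m=\psi_m,\qquad \varphi_m(A_m)=1.$$
Hence $A_m$ spans a trivial direct summand and gives an element $u_Y\ne0$. Its degree is $\delta$, and $\delta$ fixes it.

The other terms of the coproduct of $A_m$ lie in the free modules $\mathcal B(\bar V)\otimes\operatorname{span}(A_i,B_i)$ with $0<i<m$. So $u_Y$ is primitive. By $(*)$, the $u_Y$ for distinct $Y$ are independent. If $\delta$ maps into $\langle\sigma\rangle\le\bar G$, then $\delta$ acts trivially on $\Phi\mathcal B(\bar V)$. This happens whenever $Y$ generates $G$.

**The elements $e_O$.** Call $h=xy$, or its image in $\bar G$, a *generating product* if $\langle x,y\rangle=G$. Suppose $\sigma\in\langle h\rangle$, and let $O$ be the orbit of $(x,y)$.

By Proposition 3.3, the vectors $(-c)^i(a\otimes b)$ span a direct summand $E\cong\mathbb F[\mathbb Z/m]$ of $\bar V^{\otimes2}[O]$. Here $h$ acts as $c^2$, and $\sigma$ acts freely. The image of $E$ in $\mathcal B(\bar V)$ is $E$ modulo the sum of these vectors. This is a Jordan block of size $p-1$ plus a free module.

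We obtain a primitive $e_O$ of degree $h$, fixed by $h$. Distinct orbits give independent elements. If $h$ has order $p$ in $\bar G$, then $h$ acts on $\Phi\bar V$ by $\pm1$, and trivially in even lengths.

**Lemma 4.1.** *Over any field, consider a diagonal braiding whose diagram is a star with $n$ leaves, all vertex labels $-1$, and edge labels $a_i\ne\pm1$. Its Nichols algebra is infinite-dimensional if $n=4$, or if $n=3$ and $a_1=a_2=a_3$.*

*Proof.* Let $\Lambda$ be the Nichols algebra of the leaves, and let $v$ be the central vertex. The algebra of $\Lambda$-coinvariants is $\mathcal B(L)$, where $L=(\operatorname{ad}\Lambda)v$ [HS]. After a twist, $L$ is an outer tensor product of $n$ two-dimensional modules, one for each leaf.

For one leaf, the braiding on the middle weight space of $L\otimes L$ has eigenvalues $q_{vv}$ and $-a_iq_{vv}$. So in degree $\beta=2\alpha_0+\alpha_1+\dots+\alpha_n$, the $2^n$ eigenvalues are $-\prod_{i\in I}(-a_i)$, for $I\subseteq\{1,\dots,n\}$.

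In a finite-dimensional Nichols algebra, roots have multiplicity one [HS]. Hence $\dim\mathcal B(L)_\beta\le2^{n-1}+1$. So at least $2^{n-1}-1$ subsets $I$ satisfy $\prod_I(-a_i)=1$.

For three equal labels there are at most 2 such subsets. For $n=4$, the multiplicities of the four products over subsets of $\{1,2\}$ have sum of squares at most 6, and likewise for $\{3,4\}$. By Cauchy–Schwarz there are at most 6 such subsets. ∎

Call an involution $\sigma\in\bar G$ *generic* if some $\sigma$-orbit in $X$ generates $G$. If $x$ lies in a unique maximal subgroup $M$, then every involution is generic: choose $y\in X$ in a conjugate of $M$ that does not contain $\sigma$.

**Proposition 4.2.** *If $q=-1$, none of the following occurs in $\bar G$.*

(a) *An involution centralizes an indecomposable subrack with at least 5 elements.*

(b) *A generic involution is a power of $h$, where $h$ is not a 2-element, and $h$ lies in $X$ or is a generating product.*

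(c) *A generic involution centralizes a subrack of type $S_3$, and $8\mid o$.*

(d) *Commuting elements $\sigma,\tau$ have distinct odd prime orders, $\sigma$ is real, and $\sigma$ and $\sigma\tau$ are generating products.*

(e) *Both $h$ and $h\tau$ are generating products, where $h$ centralizes a quasisimple group $K$, $\tau\in K\setminus Z(K)$, and some prime divides the order of $h$ but not that of $\tau$.*

*Proof.* (a) Let $\sigma$ centralize $Y_0$. Then $\dim V_x=1$, so $u_Y$ exists for every orbit $Y$ of length 2. Work over $\langle Y_0,\deg u_Y\rangle$. By (F2), no composition factor of the module generated by $u_Y$ is linked to the module generated by $\bar V_{Y_0}$. So $Y_0$ acts on these factors by scalars.

A non-central element $\rho\in\langle Y_0\rangle'$ of odd order therefore fixes $u_Y$, and hence centralizes $Y$. Thus $\rho$ centralizes $X\setminus X^\sigma$. That set generates a normal subgroup, hence $G$, which is a contradiction.

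(b) Let $\tau\in\langle h\rangle$ have odd prime order $t$. The group $C_{\bar G}(\sigma)/\langle\sigma\rangle$ acts freely on the generating $\sigma$-orbits, and its order is at least $2t$. So $h$ has at least $2t-2\ge4$ eigenvalues different from 1 on the span of the corresponding $u_Y$. Apply Lemma 4.1, with centre a line in $\bar V_h$ or the line of $e_O$.

(c) The subrack generates a subgroup of $\bar G$ of order at least 24. As in (b), an element of order 3 in its derived group has at least 8 non-trivial eigenvalues on the span of the generating $u_Y$. Its simple representations have dimension at most 2. So four composition factors are linked to the module of type $S_3$, contrary to (F3).

(d) Let $p$ and $t$ be the orders of $\sigma$ and $\tau$. Generating orbits with product $\sigma^{\pm1}$ have length dividing $2p$, so $\tau$ permutes them freely. We obtain $2t$ mutually unlinked elements $e_O$. On their span, the product lying over $\sigma\tau$ has each $t$-th root of unity twice as an eigenvalue. Apply Lemma 4.1.

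(e) Semisimplify at a power of $h$ whose order is the given prime. We obtain primitives of degrees $h$ and $h\tau$. The stabilizer of a generating orbit of pairs is cyclic. So the perfect lift of $K$ acts non-trivially on a composition factor of the module generated by the first primitive. That factor is linked to a factor of the module generated by the second. Their supports generate a non-solvable group, contrary to (F2). ∎

**Lemma 4.3.** *Let $q$ have odd order $\ell$, and let $\sigma$ have prime order $p\ne\ell$. Consider $\sigma$-orbits of length $p$ in $X$ consisting of commuting elements with central product. There is at most one such orbit if $\ell>3$, and there are at most two if $\ell=3$.*

*Proof.* By Lemma 3.2(d), each orbit generates a quantum linear space. The product of its $p$ generators gives an even primitive of $\Phi\mathcal B(\bar V)$, with central degree and twist $q^p$. The span of these primitives has constant braiding $q^p$. This is of Cartan type with off-diagonal entries $2-\ell$, and the Cartan matrix must be of finite type. ∎

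## 5. Triples

Assume $q=-1$ and $\dim V_x=1$. Let $O$ be the orbit of a triple $(x,y,z)$ generating $G$, and suppose $g=xyz$ has order $k>1$ in $\bar G$.

Let the generators $s_1,s_2$ of $B_3$ act on $M=V^{\otimes3}[O]$ by $-c_1,-c_2$. Then $M$ is induced from a character $L$ of the stabilizer $\Gamma$ of the triple. The full twist acts on $O$ as conjugation by $g$, and on $M$ as $-g$. Let $f$ be its $k$-th power. Then $\Gamma/\langle f\rangle$ has index $d=|O|/k$ in $PSL_2(\mathbb Z)$.

We attach multiplicities to the special points of its modular curve.

- A cusp represented by $(x,y,z)$ has width $m(x,y)/\alpha$. Here $\alpha$ is the number of elements of $\langle g\rangle\le\bar G$ that act on the triple as a power of $s_1$. These elements centralize $z$.
- An elliptic point has multiplicity $\alpha$ equal to its order, 2 or 3. It can exist only if $g$ has an $\alpha$-th root in $\langle g\rangle$.

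Points with $\alpha>1$ are called *cone points*.

Let $\pi$ be the quotient of $\Gamma$ by all conjugates of powers of $s_1$ that lie in $\Gamma$. By Proposition 3.3, $L$ is a character of $\pi$. If the curve has genus $\gamma$, then
$$\pi=\Big\langle f,a_i,b_i,c_j\ \Big|\ f\text{ central},\ c_j^{\alpha_j}=f^{\beta_j},\ \prod_{i=1}^\gamma[a_i,b_i]\prod_jc_j=f^{\beta_0}\Big\rangle .$$
Compare exponent sums in $B_3$. That of $f$ is $6k$, and the cusp widths add up to $d$. This gives
$$\beta_0-\sum_j\beta_j/\alpha_j=d/(6k). \tag{4}$$

**Proposition 5.1.** *Suppose $L(f)=1$. Suppose also that $L(c_j)=1$ at some cone point, or that there are no cone points and $L$ has prime power order. Then the $\alpha_j$ are pairwise coprime, and*
$$d\prod_j\alpha_j=6k .$$

*Proof.* The quantum symmetrizer is $\Sigma=(1-s_1+s_2s_1)(1-s_2)$. The assignment $s_1\mapsto0$, $s_2\mapsto(1-s_2)v$ is a cocycle exactly when $\Sigma v=0$. So $\ker\Sigma/(M^{s_1}+M^{s_2})$ is the group of classes in $H^1(B_3,M)$ that vanish on $\langle s_1\rangle$. By Shapiro's lemma, this group is $H^1(\pi,L)$.

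Writing $h^i=\dim H^i(\pi,L)$, we obtain over any field
$$\operatorname{rank}\Sigma=\dim M-2\dim M^{s_1}+h^0-h^1 .$$
Here $\dim M^{s_1}$ is the number of $s_1$-orbits in $O$. By Proposition 3.1(b), $h^1-h^0$ is therefore unchanged by reduction modulo any prime.

Suppose $L\ne1$, and let $n$ be the number of $j$ with $L(c_j)\ne1$. In characteristic zero, cocycles vanish on $f$, and the presentation gives $h^1-h^0=2\gamma-2+n$.

If $L(c_j)=1$ and $p\mid\alpha_j$, then modulo $p$ the relation for $c_j$ imposes no condition on a cocycle vanishing on $f$. So $h^1-h^0\ge2\gamma-1+n$. If there are no cone points and $L$ is trivial modulo $p$, then $n=0$ and $h^1-h^0\ge2\gamma-1$. Both cases are impossible, so $L=1$.

Now $\dim\operatorname{Hom}(\pi,\mathbb F)$ is independent of the characteristic, so $\pi^{\rm ab}$ is torsion-free. By (4), its torsion subgroup has order $d\prod\alpha_j/(6k)$. That subgroup maps onto $(\bigoplus\mathbb Z/\alpha_j)/(1,\dots,1)$. Both claims follow. ∎

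## 6. The case $q=-1$ with $o$ even

### 6.1. Involutions

Suppose $o=2$. By Lemma 3.2, all $m(x,y)\le4$. By the Baer–Suzuki theorem the value 3 occurs, so we may identify $X$ with its image in $\bar G$. Call $x,y$ *adjacent* if $m(x,y)=3$. The Weyl groups $W(B_3)$ and $W(D_4)$ are solvable, so (F1) and Lemma 3.2(b) give two rules.

- **(B)** If $m(x,y)=3$ and $m(x,z)=4$, then $y$ and $z$ do not commute.
- **(D)** No element is adjacent to three distinct commuting elements.

*An element $z$ adjacent to no member of a subrack $\{a,b,c\}$ of type $S_3$ centralizes that subrack.* Otherwise (B) gives $m=4$ with all three members. By (B) again, $\langle a,b,zaz,zbz\rangle$ is a quotient of the affine Weyl group $\tilde A_3$. So $\langle a,b,z\rangle$ is solvable, contrary to Lemma 3.2(b). It follows that the adjacency graph is connected.

Let $X_0$ be the union of the subracks of type $S_3$ centralized by $x$.

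Suppose $X_0$ is empty, and let $y$ be adjacent to $x$. By (B), every $x'\neq x$ in $X$ commuting with $x$ is adjacent to $y$. If there were two such elements, there would be two commuting ones, contrary to (D). By the $Z^*$-theorem there is exactly one; put $\epsilon_x=xx'$. If $m(x,z)\in\{2,4\}$, then $\epsilon_z=\epsilon_x$. If $m(x,z)=3$, both lie in the normal four-group of $\langle x,x',z\rangle\cong S_4$. So the $\epsilon_z$ generate a non-trivial abelian normal subgroup, which is impossible.

So $X_0$ is non-empty. Choose $a\in X_0$ adjacent to some $y\notin X_0$. Then $y$ does not commute with $x$, so it is adjacent to $x$ by (B).

Suppose $m(x,z)=4$. By (B), $z$ is adjacent to no member of $X_0$, so it commutes with $a$. Two uses of (B) give $m(z,y)=3$, and two more give $m(zxz,y)=3$. Then $x,zxz,a$ contradict (D). Thus all $m\le3$.

An element outside a subrack of type $S_3$ generates with it a quotient of $\tilde A_2$. By (F1), it is adjacent to 0 or 2 members of that subrack. So we can extend $x,y,a$ to a Coxeter chain generating $S_5$.

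Since $V$ is a counterexample, $X$ has a further element adjacent to one of these ten transpositions. Its neighbours meet every triangle of $K_5$ in 0 or 2 edges, so they form an edge cut. A cut of shape $(2,3)$ contradicts (D). A cut of shape $(1,4)$ gives a subgroup $S_6$, in which $(56)$ centralizes the transpositions of $S_4$. This contradicts Proposition 4.2(a). Hence $o\ne2$.

### 6.2. The order $o$ is a power of 2

Suppose not. By Proposition 4.2(b), $x$ does not lie in a unique maximal subgroup.

The element $x^{12}$ centralizes $D(H,x)$ for every proper $H$. So does $x^4$, unless type $F_{42}$ occurs. By (G1), $o$ divides 12 and $x$ lies in a subrack $Y_0$ of type $F_{42}$. By Proposition 4.2(a), $o=6$.

Put $\sigma=x^3$ and $\tau=x^2$. The set $Y_0\setminus\{x\}$ consists of three $\sigma$-orbits, permuted cyclically by $x$. Their degrees act trivially on $\Phi\mathcal B(\bar V)$. So we obtain primitives $e_1,e_2$ on which $x$ acts by the two primitive cube roots of unity.

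We claim that $\tau$ moves no other $\sigma$-orbit $Y$ of length 2. Suppose it does, and let $w=\deg u_Y$.

*Case 1: $w$ commutes with $x$.* Replace $e_1,e_2$ by composition factors for $\langle x,w\rangle$ with the same $x$-eigenvalues. The three translates of $u_Y$ have degree $w$ and are fixed by $w$. If $w$ acts non-trivially on some $e_i$, they form a star around $e_i$ with three equal labels. Otherwise $e_1,e_2$ and two $x$-eigenvectors in their span form a star with four leaves around $\bar V_x$. Both contradict Lemma 4.1.

In particular, $Y_0$ is the only subrack of type $F_{42}$ containing $x$.

*Case 2: $w$ does not commute with $x$.* Apply (F2) to $K=\langle x,w\rangle$. If $w$ centralizes $\tau$, then $wY_0w^{-1}\ne Y_0$ supplies orbits excluded by Case 1. Otherwise $K$ is a quotient of $\Gamma_3$, with $|x^K|=2$ and $|w^K|=3$. Then $e_1$ and $e_2$ generate two independent $K$-modules, each having a factor linked to $\bar V_{x^K}$. This contradicts (F3).

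This proves the claim. By Lemma 3.2(a) and Proposition 4.2(a), $\tau$ also centralizes $X^\sigma$. So $X\setminus X^\tau\subseteq Y_0$. This is impossible, since $X\setminus X^\tau$ generates $G$.

### 6.3. Invariant subgroups

This subsection applies to all remaining cases, including odd $o$ and $q\neq-1$. Type $S_5$ no longer occurs, since it would require $q=-1$ and $4\mid o$, contrary to Proposition 4.2(a). Let $x$ normalize $K$, with $K\langle x\rangle\ne\bar G$.

- **(I1)** If $K$ is a central product of quasisimple groups, then $x$ centralizes $K$.
- **(I2)** If $K$ is a $t$-group for a prime $t$, then $[K,x_{t'}]$ is trivial or is one of the derived groups in (F1).

For $S$ of Lie type, let $r$ be the characteristic and $Q$ the field size. We regard $A_8$ as alternating, the Tits group as sporadic, and $Sp_4(2)'$, $G_2(2)'$, ${}^2G_2(3)'$ as $L_2(9)$, $U_3(3)$, $L_2(8)$.

If $x$ normalizes a proper parabolic subgroup $P$, with unipotent radical $R$, then $F^*(N_{\bar G}(P))$ is an $r$-group. In particular, $r'$-subgroups of $N_{\bar G}(P)$ act faithfully on $R$.

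Otherwise call $x$ *elliptic*. By the Borel–Tits theorem, an elliptic element normalizes no non-trivial $r$-subgroup of $S$. So $C_S(x)$ is an $r'$-group, and (I1) gives:

- **(E)** If $x$ is elliptic and commutes with $a\ne1$, then $C_S(a)$ has no quasisimple component of Lie type in characteristic $r$.

We also use that a semisimple algebraic automorphism whose connected centralizer is a torus has order at least the corresponding twisted Coxeter number [Re].

### 6.4. Elements of order $2^a\ge4$

**Proposition 6.1.** *Either $x$ lies in a non-split torus of $PGL_2(Q)$, with $S=L_2(Q)$ and $Q\equiv3\pmod4$, or $\bar G=M_{10}$ and $o=8$.*

*Proof.* **Let $o\ge8$.** By (G1), $x$ lies in a unique maximal subgroup. By Proposition 4.2(a),(c), applied to $x^{o/2}$, we have $D(H,x)=\langle x\rangle$ for every proper $H$. So (G2) applies, and we need only exclude socle $S^n$ with $n>1$.

Let $x^n$ induce $\theta$ on $S$, and let $W$ be a $\theta$-invariant Sylow 2-subgroup of $S$. By Lemma 3.2(a), $x^4$ centralizes $[W^n,x]$. So $n\le4$ and $\theta^2$ centralizes $W$, which gives $\theta^4=1$. In the groups of (G2), such a $\theta$ normalizes a proper subgroup $K$ of $S$ that is not a 2-group. Then $\langle x\rangle$ is not subnormal in $K^n\langle x\rangle$, a contradiction.

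**Let $o=4$.** Suppose $n>1$. Then $\theta$ is trivial with $n=4$, or an involution with $n=2$. Choose $K\le S$ of odd prime order, inverted by $\theta$ in the second case. Then $[K^n,x]$ is non-cyclic, contrary to (I2). So $n=1$, and $S$ is of Lie type by (G3).

*Suppose $r=2$ and $S\ne L_2(4),L_3(2)$.* Let $x$ normalize the Borel subgroup $B$, with unipotent radical $U$. Let $P\ge B$ be a proper $x$-invariant parabolic, and let $y\in X\cap N_{\bar G}(P)$.

If $y\notin O_2(N_{\bar G}(P))$, then $D=D(N_{\bar G}(P),y)$ has type $S_4$. By Proposition 4.2(a), no involution centralizes $D$. So $D'=A_4$, $R=O_2(D')\times C_R(D')$, and $C_R(D')=1$. Then $|R|=4$, which occurs only in the two excluded groups.

Hence every such $P$ normalizes $X\cap U\langle x\rangle$. So $x$ is transitive on the nodes of the relative Dynkin diagram, and it centralizes $B/U$.

If $x$ is outer, this leaves only the graph coset of $L_3(4)$. That coset has no element of order 4: its square would be a transvection $A^{-T}A$, whereas $A-A^T$ has even rank. If $x$ is inner, then $S$ is $Sz(Q)$ or $U_3(Q)$. The set $X\cap U$ generates $U$ and splits into at least four $U$-classes, each of size at least 4, with connected linking graph. This contradicts (F3).

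*Suppose $r$ is odd and $x$ is not elliptic.* Take $P$ minimal among $x$-invariant parabolics. Since $x$ acts faithfully on $R$, (I2) gives type $F_{20}$, $r=5$ and $R=C_5\times C_R(x)$. Also $x$ centralizes the components of $P/R$, so $P$ is a Borel subgroup. Since $Z(R)\not\le R'$, we get $S=L_2(5^f)$, and $|[R,x]|=5$ forces $f=1$. Then $x$ is real, contrary to Lemma 3.2(b).

*Suppose $r$ is odd and $x$ is elliptic.* By (E), applied to $x^2$, either $S=L_2(Q)$ or $Q=3$.

Let $Q=3$. The outer elements of order 4 for $G_2(3)$ centralize elements of order 3. In all other cases the Coxeter bound makes $x$ inner-diagonal, in type $A_2$, $A_3$ or $B_2$. Elements of order 4 in $PGL_3(3)$ and $PGL_4(3)$ are reducible. The group $PSp_4(3)\cong U_4(2)$ has been treated. In $U_3(3)$ the element $x$ lies in $L_2(7)$. In $PGU_4(3)$ it is diagonal and acts non-trivially on $SU_3(3)$. The last two contradict (I1).

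Finally let $S=L_2(Q)$ and $x\notin PGL_2(Q)$. By Shintani descent, each coset concerned has one class of elements of order 4. So $x$ normalizes a torus of order $(Q+1)/2$ that is inverted by $x^2$. By (I2), $Q=9$ and type $F_{20}$ occurs. Again $x$ is real, a contradiction. ∎

## 7. Reduction of the other cases

Now assume that $q=-1$ and $o$ is odd, or that $q$ has odd prime order $\ell$. By Lemma 3.2, two non-commuting elements of $X$ generate $G$, or else $\ell=3$ and they generate a subrack of type $A_4$. Therefore:

- **(I3)** $(x-1)^2=0$ on every $x$-invariant abelian subgroup of odd order.

Put $u=x$ if $q=-1$. Otherwise let $u$ be the $\ell$-part of $x$ in $\bar G$.

**Lemma 7.1.**

(a) *We have $u\ne1$ and $C_{\bar G}(u)=C_{\bar G}(x)$.*

(b) *Conjugates of $u$ lying in a common subgroup of prime power order commute.*

(c) *Let $q\ne-1$. A commuting set of conjugates of $u$ that generates a group of rank $\rho$ has at most $2\rho+2$ elements. Also, $u$ is conjugate to at most three of its powers.*

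*Proof.* We may assume $q\ne-1$. Let $Y\subseteq X$ be a commuting set, and let $y$ act on $V_{y'}$ by $\beta(y,y')$. By Lemma 3.2(d), $\beta(y,y')\beta(y',y)$ equals $q^2$ if $y=y'$, and 1 otherwise.

So the relations in $\mathbb Z^Y$ between the $\ell$-parts of the elements of $Y$ are totally isotropic modulo $\ell$ for the standard form. Since $Z$ is cyclic, this gives $|Y|\le2\rho+2$. The same formula shows that distinct commuting elements have distinct $\ell$-parts in $\bar G$.

If $u\ne1$, two elements of $X$ with $\ell$-part $u$ lie in the proper subgroup $C_{\bar G}(u)$. They cannot generate type $A_4$, so they are equal. Hence $C_{\bar G}(u)=C_{\bar G}(x)$.

Suppose $u=1$. Then any two distinct elements of $X$ generate $G$. Let $a\in\langle x\rangle$ have prime order $p$. Then $C_{\bar G}(a)=C_{\bar G}(x)$, and $a$ commutes with none of its other conjugates. By the $Z_p^*$-theorem [GR], $p\nmid|S|$. So $x$ acts coprimely on the socle. It normalizes, and hence centralizes, a Sylow subgroup for every prime, which is absurd. This proves (a).

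For (b), the corresponding elements of $X$ centralize the centre of the given subgroup. They cannot generate type $A_4$, so they commute.

By (a), commuting conjugates of $u$ come from commuting elements of $X$. This gives the first bound in (c), so $u$ is conjugate to at most four of its powers. Four such powers would be $u^{\pm1},u^{\pm j}$. They would give the relation $(1,1,-1,-1)$, which is not isotropic. ∎

**Proposition 7.2.** *The group $\bar G$ is almost simple, and one of the following holds.*

1. *$\bar G=A_p$ and $x$ is a $p$-cycle with $p\ge11$, or $S$ is sporadic and $o>5$.*
2. *$\bar G=L_2(p)$ and $o=p\ge5$.*
3. *$S$ is of Lie type, $x$ is elliptic, and $u$ is inner-diagonal.*
4. *$\bar G=Sz(8).3$, $o=15$ and $q=-1$.*

*Proof.* **The socle.** Suppose it is $S^n$ with $n>1$.

If $q=-1$, then $x^n$ centralizes a subgroup $K\le S$ of prime order, because $S$ has no fixed-point-free automorphism. As $n\ge3$, the conjugates of $x$ under $K^n$ do not all commute, which is impossible.

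If $q\ne-1$, every $\ell$-automorphism of $S$ centralizes an element of odd prime order. By Lemma 7.1(a), $u$ is then transitive on the factors. So $n\ge3$, and we can take $K$ of odd order, contrary to (I3).

**Alternating and sporadic groups.** Apply (I1) to (G3). A 7-cycle lies in $L_3(2)$, and the listed sporadic elements of orders 3 and 5 lie in subgroups $A_5$. This leaves case 1.

**$x$ is an $r$-element.** Then $r$ is odd, and $x$ normalizes a Sylow $r$-subgroup $U$ of $S$. An outer $x$ has a Jordan block of size at least 3 on $U/\Phi(U)$, so it has non-commuting conjugates in $U\langle x\rangle$. Thus $x\in U$.

For every proper parabolic $P\ge U$, the set $X\cap P$ lies in $O_r(P)$, so $P$ normalizes $X\cap U$. Hence $S$ has rank one.

In $U_3(Q)$ and ${}^2G_2(Q)$, an $r$-element has non-commuting conjugates in $U$, or lies in a subgroup $SL_2(Q)$ or ${}^2G_2(3)$. By (I1) this leaves the transvections of $U_3(3)$. They are real, contrary to Lemma 3.2(b).

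In $L_2(r^f)$, the element $x$ lies in $L_2(r)$, so $f=1$ or $r=3$. If $r=3$, type $A_4$ occurs, so $\ell=3$ and $f$ is odd. Then $U$ contains $(3^f-1)/2>2f+2$ conjugates of $x$, contrary to Lemma 7.1(c). This leaves case 2.

**$x$ is neither elliptic nor an $r$-element.** Take $P$ maximal among proper $x$-invariant parabolics. By (I2), $r=2$, $\ell=3$, the odd part of $x$ is $u$ and has order 3, and $[R,u]$ is $C_2^2$ or $Q_8$.

Suppose $o>3$. By (G1), $C_S(u)\le P$. So $C_R(u)\le O_2(C_S(u))=1$ and $|R|=4$. Then $N_{\bar G}(P)\le S_4$, which is impossible. So $o=3$, and $x$ is not real.

If $x$ is not inner-diagonal, it acts semilinearly on, or cyclically permutes, root subgroups of $P$ of total order at least $2^6$. This is incompatible with $|D(N_{\bar G}(P),x)'|\le8$. The only exception is $L_2(8)$, where $x$ acts non-trivially on $C_7$, contrary to (I3).

So $x$ is inner-diagonal. Being non-real, it lies in type $A$, $D_{\rm odd}$ or $E_6$. A quasisimple component of $P/R$ would commute with $x$. It would then centralize the image of $[R,x]$ in $R/\Phi(R)$, where it has no non-zero fixed points. So $P$ is solvable.

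Hence $S$ has rank one, or is $L_3(2)$, $U_4(2)$ or $U_5(2)$. In $L_2(Q)$ and $L_3(2)$ the element $x$ is real. In $U_3(Q)$ we have $|[R,x]|\ge16$. In $U_5(2)$ the element $x$ acts non-trivially on a subgroup $U_4(2)$. In $U_4(2)\cong PSp_4(3)$ it is unipotent. All these cases have been excluded.

**$x$ is elliptic and $u$ has order $d>1$ modulo inner-diagonal automorphisms.**

First let $S$ be $D_4(Q)$ or ${}^3D_4(Q)$, with $3\mid d$. Apply (E) and the Borel–Tits theorem to an element of order 3 in $\langle u\rangle$. This gives $Q=2$. The outer elements of odd order then have order 3, 9 or 21. The first two kinds have centralizers of even order, and the third lies in $3\times G_2(2)$, contrary to (I1).

In all other cases, a generator of $\langle u\rangle$ is induced by a Steinberg endomorphism of the adjoint algebraic group. Since $C_S(u)$ is an $r'$-group, $y=u^d$ is regular semisimple. Let $T$ be its connected centralizer, of rank $n$. Let $F$ be the defining endomorphism, and put $T_0=T^F\cap S$.

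Choose a prime $p\mid d$, and let $K\le T^F$ be the kernel of the norm map of $u^{d/p}$. Put $Q_0=Q^{1/p}$, or $Q_0=Q^{1/(2p)}$ for Suzuki and Ree groups. Then
$$|K|\ge\left(\frac{Q_0^p-1}{Q_0+1}\right)^n .$$
By (I3), the odd part of $K\cap S$ has exponent dividing $p$, so its order is at most $p^n$. By (I2), the 2-part is trivial, or has order 4 with $p=\ell=3$ and $r\ge5$. The index of $K\cap S$ in $K$ is at most $2^n$, and it is 1 for Suzuki and Ree groups.

A non-trivial 2-part would force $n=1$, where $|K|=Q_0^2\pm Q_0+1$ is odd. The inequality therefore leaves only
$$(Q_0,p)=(2,3),\ (\sqrt3,3),\ (\sqrt2,3),\ (\sqrt2,5),\ (\sqrt2,7).$$

In the first case, $[T_0,u]$ is non-trivial, has exponent 3, and is centralized by $x$. By (E) its non-trivial elements are regular, so the type is $A_1$ or $A_2$. Since $K$ is a 3-group, either $S=L_2(8)$ and $T^F=C_9$, or $S=U_3(8)$ and $T^F=C_9^2$. By (I3), $u$ acts on $T^F$ as a scalar.

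In the other cases, $y$ has order 5, 7 or 13, and lies in $Sz(2)$, ${}^2G_2(3)$ or ${}^2F_4(2)$ respectively. Unless $S=Sz(32)$, some power of $u$ is a field automorphism. Then (I1) excludes the Ree groups. For $Sz(128)$ we have $|K|=29$, which is impossible. The group $Sz(8)$ gives case 4.

There remain $L_2(8)$, $U_3(8)$ and $Sz(32)$. In each, $T^F$ is a $p$-group, $C_{T^F}(u)$ has exponent $p$, and $u$ centralizes $N_S(T)/T_0$. For $w\in N_S(T)$, Lemma 7.1(b) gives $u^w=ua$ with $a\in C_{T^F}(u)$. Hence $y^w=y$. This is false for a suitable $w$. ∎

## 8. The twist is $-1$

Suppose $q\ne-1$. We go through the cases of Proposition 7.2.

In case 1, if $\ell\ge11$ then $u$ is conjugate to at least five of its powers. The remaining orders are 15, 69 and 87 with $\ell\le5$, and there $C(u)\ne C(x)$. Both contradict Lemma 7.1.

In case 2, Lemma 7.1(c) gives $p\le7$. Then $x$ is elliptic in $L_2(4)$ or $L_3(2)$.

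So we are in case 3. The element $u$ is regular in a torus $T$, and $x$ centralizes $T_0=T^F\cap S$.

**Step 1: $O_\ell(T_0)$ is cyclic.** Otherwise every root vanishes on some non-trivial $a\in O_\ell(T_0)$. By (E), the root lies in a component $A_1(2)$, $A_1(3)$ or ${}^2A_2(2)$ of the centralizer of $a$.

The second is impossible, since $u$ is regular of odd order. In the third, $u$ has non-commuting conjugates in a 3-group. So every root lies in a component $A_1(2)$. Then $T^F$ is elementary abelian of order $3^n$, and $u$ is regular of order 3. This forces $S=U_3(2)$, which is not simple.

**Step 2: $\ell$ does not divide $|\operatorname{Outdiag}S|$.** Otherwise $S$ has type $A^\varepsilon$ or $E_6^\varepsilon$, with $\ell\mid Q-\varepsilon$. The element $u$ normalizes a torus of order $(Q-\varepsilon)^n$, and induces on it a Weyl group element $w$.

By Lemma 7.1(b), $(w-1)^2=0$ on the $\ell$-part of this torus in $S$. Jordan forms on the reflection module show that either $w=1$, or $\ell=3$ and $w$ is fixed-point-free of order 3 in type $A_2$ or $E_6$.

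If $w=1$, Step 1 forces type $A_2$ and $u^3=1$. If $w\ne1$ in type $E_6$, then $u^9=1$, so $u$ is not regular. Thus $u$ has order 3 in type $A_2$.

If $u\in S$, it has eight commuting conjugates in a group $C_3^2$, contrary to Lemma 7.1(c). If $u\notin S$, write it as a monomial matrix of 3-power order whose permutation is a 3-cycle. The matrix with the same diagonal factor and the opposite cycle is a conjugate in the same 3-group, and it does not commute with $u$. This contradicts Lemma 7.1(b).

**Step 3.** Now $C_S(u)=T_0$, and $N_S(T)$ normalizes $\langle u\rangle$. So $|N_S(T):T_0|\le3$. The only such tori are:

- the tori of $L_2(Q)$;
- the split tori of $Sz(Q)$ and ${}^2G_2(Q)$;
- cycle types $(2,1)$ and $(3)$ in $A_2^\pm$, and $(3,1)$ in $A_3^\pm$.

In the second item, $x$ normalizes a Borel subgroup, so it is not elliptic.

For types $(2,1)$ and $(3,1)$, the element $x$ normalizes the unique $F$-stable subsystem subgroup of type $A_1$ or $A_2$. By (I1) that subgroup is solvable. This leaves $L_3^\pm(3)$, where $|T_0|=8$; $U_4(2)$, excluded as in Step 1; and $L_3(2)$, where $x$ acts non-trivially on $C_7$. None is possible.

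For the other tori, an automorphism centralizing $T_0$ lies in $T^F$, with two exceptions. For $L_3(4)$ the exception lies in $2\times L_3(2)$, contrary to (I1). For $L_2(4)$ it is an element of order 6 in a non-split torus of $PGL_2(5)$.

So we may assume that $x$ lies in a Coxeter torus of $PGL_2(Q)$ or $PGL_3^\pm(Q)$. Take $\sigma$ of order 2 or 3 generating its Weyl group. The $\sigma$-orbit of $x$ is commutative, with product 1 in $\bar G$.

The translates of this orbit under $C_{\bar G}(\sigma)$ contradict Lemma 4.3, except in two cases. (For order 6 in $PGL_2(5)$, take $\sigma$ to be a transposition.) The first exception is order 3 in $A_5$, which is real and gives type $A_4$, contrary to Lemma 3.2(b). The second is order 7 in $L_2(7)$.

In that case write $x=\tilde xt$, with $\tilde x\in G'$ of order 7 and $t$ central. Let $\kappa=\omega(t)$, and let $\tilde x$ act on $V_x$ by $\chi$. Lemma 3.2(d), applied to $x$ and $\tilde x^2t$, gives $\kappa^2\chi^6=1$. So $q=\kappa^3$, and $\kappa$ has order 7.

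There is a pair with $m=4$, given by upper and lower unipotent matrices with entries $1$ and $-2$. On its orbit, $(-c)^4=\kappa^8q^{-4}$ has order 7. So $1+c$ is invertible there, but singular modulo 7. This contradicts Proposition 3.1(b). Hence $q=-1$.

## 9. End of the proof

It remains to treat Propositions 6.1 and 7.2 with $q=-1$. Unless $o=4$, the element $x$ lies in a unique maximal subgroup by (G1), so all involutions are generic. If $o$ is odd, every non-commuting pair generates $G$.

### 9.1. Alternating and sporadic groups, and $Sz(8).3$

In $A_p$, take $x=(1\,2\cdots p)$ and $\sigma=(1\,5)(6\,9)$. Then $x\sigma$ has cycles of lengths 4 and 3. So $x\cdot\sigma x\sigma$ has order divisible by 6, contrary to Proposition 4.2(b).

For sporadic groups, (I1) and the subgroups $L_2(11)$, $L_2(19)$, $L_2(29)$, $L_2(31)$ and $M_{23}$ leave only
$$M_{23},\ J_1,\ J_4,\ Ly,\ Fi_{24}',\ B,\ M.$$
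By Proposition 4.2(b), it suffices to find $h\in XX$ of even order that is not a 2-element. We have $h\in XX$ whenever
$$\sum_{\chi\ne1}|\chi(x)|^2|\chi(h)|/\chi(1)<1. \tag{5}$$
The left side is at most $(|C(x)|-1)\sqrt{|C(h)|}/d_0$, where $d_0$ is the least non-trivial character degree.

For $J_1$ we have $d_0=56$; take $h$ self-centralizing of order 6. For the last five groups, $d_0$ is 1333, 2480, 8671, 4371 and 196883. Take $h$ of order 66, 22, 60, 70 and 94 respectively, so that $|C(h)|<100$. For $M_{23}$, take $h$ of order 14. Characters not vanishing at $h$ satisfy $|\chi(x)|\le1$, so the sum is at most $\sqrt{22\cdot13}/22<1$.

In $Sz(8).3$, let $\sigma$ be the 3-part of $x^2$. Five irreducible characters of $S$ are invariant, and their extensions have absolute value 1 at $x$. Since $|C_S(\sigma)|=20$, the coset version of (5) has left side at most $2\sqrt{19}/14<2/3$.

So $\sigma$ has more than $|S|/75$ factorizations in $XX$, of which only four are commuting. The element $x$ permutes the resulting $e_O$ in 5-cycles. This gives a star with four leaves around a line of $\bar V_x$, contrary to Lemma 4.1.

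### 9.2. Elliptic inner-diagonal elements

*Every semisimple $h\ne1$ in the coset $x^2S$ lies in $XX$.* This is Gow's argument [Gow]. The number of factorizations is a non-zero multiple of
$$\sum_\chi\chi(x)^2\,|h^{\bar G}|\,\overline{\chi(h)}/\chi(1).$$
Characters not lying over the Steinberg character belong to $r$-blocks of full defect, so their terms vanish modulo a prime above $r$. The $|\bar G:S|$ extensions of the Steinberg character contribute equal units. Since $r\nmid|\bar G:S|$, the sum is non-zero.

**Suppose $S$ is not $L_2(Q)$ or $Sz(Q)$.** Then $o$ is odd. Assume that some semisimple $h\ne1$ in $x^2S$ has a quasisimple component $K$ in its centralizer. Choose a semisimple $\tau\in K$ as in Proposition 4.2(e). By (E), no element of $X$ centralizes a non-trivial power of $h$. So $h$ and $h\tau$ are generating products, a contradiction.

If $x\notin S$, such an $h$ lies in the centre of a Levi subgroup of type $A_{n-1}^\pm$ in $A_n^\pm$, or $D_5^\pm$ in $E_6^\pm$. If $x\in S$, use an involution for odd $Q$, the centre of a Levi subgroup for even $Q\ge4$, and one of $3\times A_5$, $3\times U_4(2)$, $3\times L_2(8)$ for $Q=2$. This fails only for
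$$L_3(3),\ L_3(4),\ U_3(3),\ U_4(2),\ U_4(3),\ G_2(3).$$
In the last five groups, the elliptic elements of odd order lie in subgroups $A_6$, $A_7$, $L_2(7)$ or $L_2(13)$, or are unipotent in $PSp_4(3)$. So only $L_3(3)$ with $o=13$ remains.

**Suppose $S$ is $L_2(Q)$ or $Sz(Q)$.** Assume that $S$ has an element $h$ of order $pt$, for distinct primes $p,t$. It is semisimple.

If $o$ is even, non-generating pairs generate 2-groups or $S_4$ in $\bar G$. If $o$ is odd, their products have order 1 or $o$. In a given torus there are at most two such non-trivial products for $L_2(Q)$, and at most eight for $Sz(Q)$. So we may choose $h$ to be a generating product.

If $p=2$, Proposition 4.2(b) applies once the involution $\sigma\in\langle h\rangle$ is known to be generic. Only $o=4$ needs an argument. Choose $y\in X$ such that $\sigma y^2$ is conjugate to $h$. Then $\langle y,\sigma\rangle$ is neither a 2-group nor $S_4$, so the $\sigma$-orbit of $y$ generates $G$.

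If $pt$ is odd, name the primes so that $p\ne o$, and so that $p\ne3$ when $o$ is even. Then the $p$-part of $h$ is a real generating product, and Proposition 4.2(d) applies.

So all elements of $S$ have prime power order. By [Su], $S$ is $L_2(Q)$ with $Q\in\{4,5,7,8,9,17\}$, or $Sz(8)$, or $Sz(32)$. Order 3 in $A_5$ and $L_2(17)$ is excluded by Lemma 3.2(b). Order 5 in $A_6$ is excluded by (I1).

### 9.3. The last cases

The following pairs $(\bar G,o)$ remain.

| $\bar G$ | $L_2(p)$ | $L_2(8)$ | $L_2(17)$ | $L_3(3)$ | $Sz(8)$ | $Sz(32)$ | $PGL_2(7)$ | $L_2(7)$ | $M_{10}$ |
|---|---|---|---|---|---|---|---|---|---|
| $o$ | $p$ | 3, 9 | 9 | 13 | 5, 13 | 5, 25, 41 | 8 | 4 | 8 |

In each case $C_{\bar G}(x)$ is cyclic of prime power order. So $C_G(x)$ is abelian, $\dim V_x=1$, and $X\to\bar G$ is injective. We apply §5.

If $o$ is odd, write $x=\tilde xt$ with $\tilde x\in G'$ of order $o$ and $t$ central. Let $\tilde x$ act on $V_x$ by $\chi$. The element $\tilde x$ is conjugate to some $\tilde x^j$ with $j-1$ prime to $o$. Proposition 3.3 for this commuting pair gives $\chi^{(j-1)^2}=1$. So $\chi=1$ and $\omega(t)=-1$. Thus $-c$ is the braiding of $V$ as a module over $G'$ with support $\tilde x^{G'}$.

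In $L_2(p)$ and $L_2(17)$ there is a pair with $m=3$. Its $\delta^2$ is the image of $-I\in SL_2$. So Proposition 3.3 gives $G'=S$ in these cases.

**The group $L_2(p)$ with $o=p$.** Here $L=1$. Take
$$x=\begin{pmatrix}3&4\\-1&-1\end{pmatrix},\qquad y=\begin{pmatrix}1&0\\-1&1\end{pmatrix},\qquad z=\begin{pmatrix}1&1\\0&1\end{pmatrix}.$$
In $\bar G$ we have $xy=z^{-4}$ and $g=z^{-3}$. So $k=p$, and the cusp of this triple has $\alpha=p$. By Proposition 5.1, $d$ divides 6.

Since $m(y,z)=3$, there is another cusp, of width 3. So $d=6$ and there are no elliptic points. But a torsion-free subgroup of index 6 has cusp widths $(2,2,2)$, $(4,1,1)$ or $(6)$. This is a contradiction.

**The groups $L_2(8)$, $L_2(17)$, $L_3(3)$, $Sz(8)$, $Sz(32)$ and $PGL_2(7)$.** Choose a generating pair with $xy$ of order 7, 8, 13, 7, 31 and 7 respectively. Then $m(x,y)=7$ or $m(x,y)>12$. Choose $z\in X$ with $g=xyz$ an involution in $\bar G$. Both choices are possible by §9.2 and the character tables.

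There are no cone points. First, $g$ centralizes no element of $X$, so all cusps have $\alpha=1$. Second, $k=2$ excludes elliptic points of order 2. Third, an elliptic point of order 3 would be a triple $(a,b,a)$ with $aba=bab$. The orbit of such a triple has at most 8 elements, whereas $|O|\ge14$.

The character $L$ has prime power order. For $Sz(8)$ its values are $\pm1$. In the other cases, the relevant prime is the one dividing $o$.

Also $L(f)=1$. This is clear when $o$ is odd and $G'=S$. In $2.Sz(8)$, involutions lift to involutions. In $PGL_2(7)$ there is a pair with $m=3$, whose $\delta$ satisfies $\delta^2=1$ by Proposition 3.3. The element $g$ is conjugate to $\delta$ times a central element of order at most 2.

Proposition 5.1 now gives a torsion-free subgroup of index 12, so $m(x,y)=7$. No such subgroup has a cusp of width 7. In genus zero this follows from Beauville's list [Be]. In genus one the widths would be $(7,5)$, and there is no triangulation of the torus with these vertex degrees [IKRSS].

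**The groups $L_2(7)$ with $o=4$, and $M_{10}$.** We can write $x=\tau w$, where $\tau\in G'$ has order 3, $w$ has order 4 in $\bar G$, and $x,w$ generate $G$. For $M_{10}$ this follows from the character table. For $L_2(7)$, each $\tau$ has 12 such expressions, of which only 6 lie in subgroups $S_4$.

The triple $(x,\,w^{-1}xw,\,w^{-2}xw^2)$ has product $g=w^3$, so it generates $G$ and $k=4$. The rotation braid acts on its line in $M$ as $-w$. So the triple is an elliptic point of order 3. Its local generator $c_j$ satisfies $c_j^3=f$ and $L(c_j)=\omega(w^4)^3$.

We check that $L(c_j)=1$. For $L_2(7)$ we have $w^4=x^4$, which acts by $q^4=1$.

For $M_{10}$, the centre of $G'$ has odd order. Otherwise $x$ would centralize an element of order 8 in $SL_2(9)$, on which it acts as a power $\pm3$. Now take a pair with $xy$ of order 5. Modulo $Z(G')$ we have $w^4=(xy)^{10}$, since both are central and have the same image in $G/G'$. By Proposition 3.3, $(xy)^{10}=1$. So $\omega(w^4)^3=1$.

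By Proposition 5.1, $d\prod\alpha_j=24$, and there is exactly one elliptic point of order 3. Hence $d\equiv1\pmod3$. There are no elliptic points of order 2, and the cusp multiplicities divide 4 and are pairwise coprime. So $d=4$, the cusp widths are $(3,1)$, and one cusp has $\alpha=2$.

At that cusp, $xy$ lies in the 2-group $C_{\bar G}(g^2)$. So it is the cusp of width 1, with $m=2$, and the other cusp has $m=3$.

In $M_{10}$, a pair with $m=3$ would make $xyx$ an involution outside $A_6$, and there are none. In $L_2(7)$, the cusp with $\alpha=2$ is a triple $(x,x^{-1},z)$ in which $z^2$ inverts $x$. Then $x$ and $z$ both normalize the four-group $\langle x^2,z^2\rangle$, so the triple does not generate.

These contradictions complete the proof of Theorem A. ∎

## References

[AAHLRV] N. Andruskiewitsch, I. Angiono, I. Heckenberger, S. Lentner, C. Reiher, L. Vendramin, *Higher Fomin–Kirillov algebras are infinite-dimensional*, arXiv:2610.10144.

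[AC] N. Andruskiewitsch, G. Carnovale, *Hopf algebras over Chevalley groups*, arXiv:2603.12428.

[AFGV1] N. Andruskiewitsch, F. Fantino, M. Graña, L. Vendramin, *Finite-dimensional pointed Hopf algebras with alternating groups are trivial*, Ann. Mat. Pura Appl. 190 (2011).

[AFGV2] N. Andruskiewitsch, F. Fantino, M. Graña, L. Vendramin, *Pointed Hopf algebras over the sporadic simple groups*, J. Algebra 325 (2011).

[AHV] N. Andruskiewitsch, I. Heckenberger, L. Vendramin, *Pointed Hopf algebras of odd dimension and Nichols algebras over solvable groups*, arXiv:2411.02304.

[Atlas] J. Conway, R. Curtis, S. Norton, R. Parker, R. Wilson, *Atlas of Finite Groups*, Oxford, 1985.

[Be] A. Beauville, *Les familles stables de courbes elliptiques sur $\mathbf P^1$ admettant quatre fibres singulières*, C. R. Acad. Sci. Paris 294 (1982).

[Ch] W. Chen, *Nonabelian level structures, Nielsen equivalence, and Markoff triples*, Ann. of Math. 199 (2024).

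[ETW] J. Ellenberg, T. Tran, C. Westerland, *Fox–Neuwirth–Fuks cells, quantum shuffle algebras, and Malle's conjecture for function fields*, arXiv:1701.04541.

[FV] F. Fantino, L. Vendramin, *On twisted conjugacy classes of type D in sporadic simple groups*, arXiv:1107.0310.

[GLS] D. Gorenstein, R. Lyons, R. Solomon, *The Classification of the Finite Simple Groups, Number 3*, AMS, 1998.

[Gow] R. Gow, *Commutators in finite simple groups of Lie type*, Bull. London Math. Soc. 32 (2000).

[GR] R. Guralnick, G. Robinson, *On extensions of the Baer–Suzuki theorem*, Israel J. Math. 82 (1993).

[GT] R. Guralnick, G. Tracey, *On the generalized Fitting height and insoluble length of finite groups*, arXiv:1910.04692.

[GTT] R. Guralnick, H. Tong-Viet, G. Tracey, *Weakly subnormal subgroups and variations of the Baer–Suzuki theorem*, arXiv:2402.00804.

[H] I. Heckenberger, *Classification of arithmetic root systems*, Adv. Math. 220 (2009).

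[HLV] I. Heckenberger, A. Lochmann, L. Vendramin, *Nichols algebras with many cubic relations*, Trans. Amer. Math. Soc. 367 (2015).

[HMV] I. Heckenberger, E. Meir, L. Vendramin, *Finite-dimensional Nichols algebras of simple Yetter–Drinfeld modules (over groups) of prime dimension*, arXiv:2306.02989.

[HS] I. Heckenberger, H.-J. Schneider, *Hopf Algebras and Root Systems*, AMS, 2020.

[HV1] I. Heckenberger, L. Vendramin, *The classification of Nichols algebras over groups with finite root system of rank two*, J. Eur. Math. Soc. 19 (2017).

[HV2] I. Heckenberger, L. Vendramin, *A classification of Nichols algebras of semisimple Yetter–Drinfeld modules over non-abelian groups*, J. Eur. Math. Soc. 19 (2017).

[IKRSS] I. Izmestiev, R. Kusner, G. Rote, B. Springborn, J. Sullivan, *There is no triangulation of the torus with vertex degrees 5, 6, …, 6, 7 and related results*, Geom. Dedicata 166 (2013).

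[KS] M. Kapranov, V. Schechtman, *Shuffle algebras and perverse sheaves*, Pure Appl. Math. Q. 16 (2020).

[Mi] A. Minets, *Quantum wreath products and Yang–Baxter equations*, arXiv preprint, September 2026.

[Re] M. Reeder, *Torsion automorphisms of simple Lie algebras*, Enseign. Math. 56 (2010).

[Su] M. Suzuki, *On a class of doubly transitive groups*, Ann. of Math. 75 (1962).

[Z] Y. Zhang, *On the Fomin–Kirillov algebras*, arXiv:2610.20033.
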